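\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\lin}{\operatorname{span}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ar}{\rightsquigarrow}

\begin{document}

\title{Homomorphism-homogeneous Banach spaces\\ and the converse of Kirszbraun's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pair $(X,Y)$ of real Banach spaces has the extension property if every nonexpansive map from a subset of $X$ into $Y$ has a nonexpansive extension to $X$. We show that $(X,X)$ has this property if and only if $X$ is a Hilbert space or is hyperconvex, which settles a problem going back to work of Gr\"unbaum and Sch\"onbeck. The proof starts from maps with finite domain, for which we also classify pairs. If $X$ is not a Hilbert space, then all such maps extend exactly when $Y$ is an $L_1$-predual. If $X$ is an infinite-dimensional Hilbert space, then they all extend exactly when $Y^{**}$ is a Hilbert $C(K)$-module. The only pairs left unclassified are those where $X$ is a finite-dimensional Hilbert space and $Y$ contains $\ell_1$. In particular, all finite-dimensional pairs are determined.
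\end{abstract}

\section{Introduction}\label{secintro}

Our aim is to find the Banach spaces for which Kirszbraun's theorem is true. All spaces are real and nonzero, and are identified when linearly isometric. A pair $(X,Y)$ has the \emph{extension property} if each nonexpansive map from a subset of $X$ into $Y$ extends to a nonexpansive map from $X$ into $Y$. There are two classical sources of such pairs. Kirszbraun \cite{kir} and Valentine \cite{val} showed that any two Hilbert spaces form one. Also, $X$ may be arbitrary if $Y$ is \emph{hyperconvex}, meaning that every pairwise intersecting family of closed balls in $Y$ has a common point \cite{ap}. The history of the subject is told in \cite{dgk,gut}. In the converse direction, the basic result is the following (see also \cite[Chapter 2]{bl} and \cite{dg}).

\begin{thm}[Gr\"unbaum \cite{gru}, Sch\"onbeck \cite{sch1}]\label{old}
Let $(X,Y)$ have the extension property, with $\dim X,\dim Y\ge2$.
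\begin{enumerate}
\item[(i)] If both spaces are two-dimensional, then both are Euclidean or $Y=\ell_\infty^2$.
\item[(ii)] If $Y$ is strictly convex, then $X$ and $Y$ are Hilbert spaces.
\end{enumerate}
\end{thm}

This leaves two problems: to describe the pairs when $Y$ is not strictly convex, and in particular to decide whether the two classical sources account for all pairs $(X,X)$. Sch\"onbeck \cite{sch2} answered the latter question under additional assumptions, such as finite dimension; for related work see \cite{van,dfk}. As far as we know, both problems have remained open in general.

We approach them through the theory of homomorphism-homogeneity begun by Cameron and Ne\v{s}et\v{r}il \cite{cn}. If a metric space is given the relations $d(x,y)\le r$ for $r\ge0$, then its \emph{homomorphisms} are the nonexpansive maps. Following Lockett \cite{loc}, call $X$ \emph{$\HH$-morphic} to $Y$ if each homomorphism from a finite subset of $X$ into $Y$ extends to a homomorphism on $X$, and call $X$ \emph{$\HH$} if it is $\HH$-morphic to itself.

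Lockett classified the finite connected-homomorphism-homogeneous graphs by reducing everything to one-point extensions. A homomorphism must take a set with a common neighbour to another such set, so a few well-chosen maps determine the graph. In particular, a smallest set with no common neighbour forces a very special subgraph, which can then be mapped onto that set. We use the same plan, with common points of balls in place of common neighbours.

Two families appear in the answer. An \emph{$L_1$-predual} is a space whose dual is some $L_1(\mu)$; examples are $c_0$ and the spaces $C(K)$, for $K$ compact Hausdorff. A \emph{Hilbert $C(K)$-module} is a Banach space $Z$ which is a $C(K)$-module, and has a symmetric $C(K)$-bilinear form with values in $C(K)$ such that $\langle z,z\rangle\ge0$ and $\|z\|^2=\|\langle z,z\rangle\|_\infty$. Examples are the spaces $C(K;H)$ with $H$ a Hilbert space, and all $\ell_\infty$-sums of Hilbert spaces.

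Our first result concerns pairs.

\begin{thm}\label{pairs}
Let $X,Y$ be Banach spaces with $\dim X\ge2$.
\begin{enumerate}
\item[(a)] Suppose $X$ is not a Hilbert space. Then $X$ is $\HH$-morphic to $Y$ if and only if $Y$ is an $L_1$-predual.
\item[(b)] Suppose $X$ is a Hilbert space, and that either $X$ is infinite-dimensional or $Y$ has no subspace isomorphic to $\ell_1$. Then $X$ is $\HH$-morphic to $Y$ if and only if $Y^{**}$ is a Hilbert $C(K)$-module for some $K$.
\end{enumerate}
\end{thm}

It was known that $L_1$-preduals can be characterised by extension from \emph{all} domains (Lindenstrauss \cite{lin}, Rueda Zoca \cite{rz}). Part (a) shows that any single non-Euclidean plane is enough. If $Y$ is a dual space, then by weak* compactness being $\HH$-morphic to $Y$ is equivalent to the extension property. The following case includes all finite-dimensional pairs.

\begin{cor}\label{refl}
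Let $\dim X\ge2$ and let $Y$ be reflexive. Then $(X,Y)$ has the extension property if and only if either $Y=\ell_\infty^n$ for some $n$, or $X$ is a Hilbert space and $Y$ is a finite $\ell_\infty$-sum of Hilbert spaces.
\end{cor}

For a single space we need no side conditions.

\begin{thm}\label{self}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(i)] $X$ is $\HH$ if and only if it is a Hilbert space or an $L_1$-predual.
\item[(ii)] $(X,X)$ has the extension property if and only if $X$ is a Hilbert space or is hyperconvex.
\end{enumerate}
\end{thm}

By the theorem of Nachbin, Goodner and Kelley (see \cite{lac}), the hyperconvex spaces in (ii) are the spaces $C(K)$ with $K$ extremally disconnected.

Section~\ref{secprelim} lists the results that we quote and sets up one-point extensions, and Section~\ref{seccorr} contains the lemmas that hold for every domain. The two parts of Theorem~\ref{pairs} are proved in Sections~\ref{secnon} and \ref{sechil}, and Theorem~\ref{self} in Section~\ref{secself}. Section~\ref{secopen} discusses the pairs that remain.

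\section{Preliminaries}\label{secprelim}

\subsection{Banach spaces}

We write $B(y,r)$ for a closed ball, $B_Y$ for the unit ball of $Y$, and $\ext C$ for the set of extreme points of $C$. Each space is regarded as a subspace of its bidual, and we write $\chi(z)$ for the pairing of $\chi\in Y^*$ with $z\in Y^{**}$. A \emph{plane} is a two-dimensional space. For a unit vector $\varphi\in Y^*$ let
\[ F_\varphi=\{a\in B_{Y^{**}}:\varphi(a)=1\}, \]
which is a nonempty weak* compact face of $B_{Y^{**}}$.

For a unit vector $e\in Y$ let $S_e=\{\chi\in B_{Y^*}:\chi(e)=1\}$. We view elements of $Y$ as functions on $S_e$, and write $y\le z$ if this inequality holds on $S_e$. Recall that
\begin{equation}\label{deriv}
\lim_{R\to\infty}\big(\|Re+y\|-R\big)=\max_{\chi\in S_e}\chi(y).
\end{equation}
The vector $e$ is \emph{smooth} if $S_e$ has just one member, its \emph{support functional}. All but countably many unit vectors of a plane are smooth.

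Besides the standard separation, compactness and Krein--Milman theorems, we use the following results.

\begin{enumerate}
\item[(F1)] (Lindenstrauss \cite[Theorem 6.1]{lin}.) $Y$ is an $L_1$-predual if and only if $Y^{**}$ is hyperconvex, if and only if every finite pairwise intersecting family of closed balls in $Y$ has a common point.
\item[(F2)] (Local reflexivity; see \cite{bl}.) Given finite-dimensional $E\subseteq Y^{**}$ and $G\subseteq Y^*$, and $\eps>0$, there is a linear $T:E\to Y$ fixing $E\cap Y$ pointwise, with $(1-\eps)\|z\|\le\|Tz\|\le(1+\eps)\|z\|$ and $\chi(Tz)=\chi(z)$ for $z\in E$, $\chi\in G$.
\item[(F3)] (Haydon \cite{hay}.) If $Y$ has no subspace isomorphic to $\ell_1$, then $B_{Y^*}$ is the norm-closed convex hull of $\ext B_{Y^*}$.
\item[(F4)] (Choquet; see \cite{alf}.) If $S$ is a metrisable compact convex set, then every bounded functional on the space $A(S)$ of continuous affine functions is given by a signed Borel measure concentrated on $\ext S$.
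\item[(F5)] (Kakutani, Stone, Nakano; see \cite{alf,lac}.) If a complete order unit space is a vector lattice, then its extreme states form a compact set $K$, and restriction identifies the space with $C(K)$. If the lattice is Dedekind complete, then $K$ is extremally disconnected, that is, open sets have open closures.
\item[(F6)] (Bishop--Phelps.) The norm-attaining functionals on a Banach space are norm dense in its dual.
\item[(F7)] (Jordan--von Neumann.) A Banach space is a Hilbert space if all planes in it are Euclidean.
\end{enumerate}

In any plane $X$ we fix Euclidean norms with $|\cdot|_2\le\|\cdot\|\le|\cdot|_1$, and vectors $u_1,u_2$ with $\|u_i\|=|u_i|_i=1$. These are obtained by rescaling an arbitrary Euclidean norm; if $X$ is Euclidean we use its own norm. The vector $u_1$ is smooth, with support functional $\langle u_1,\cdot\rangle_1$.

\subsection{One-point extensions}

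Write $X\ar Y$ if, for each homomorphism $f$ from a finite set $A\subseteq X$ into $Y$, each $x_0\in X$ and each $\eps>0$, there is $y\in Y$ with
\[ \|y-f(x)\|\le\|x_0-x\|+\eps\qquad(x\in A). \]
This holds if $X$ is $\HH$-morphic to $Y$, and it passes to subspaces of $X$. We will specify homomorphisms by listing values $x_i\mapsto y_i$. Any list with $\|y_i-y_j\|\le\|x_i-x_j\|$ is automatically well defined.

\begin{lem}\label{bidual}
The following are equivalent: $X\ar Y$; the pair $(X,Y^{**})$ has the extension property; $X\ar Y^{**}$.
\end{lem}

\begin{proof}
Suppose $X\ar Y$. By Zorn's lemma and weak* compactness of balls, it is enough to extend a homomorphism $f:A\to Y^{**}$, with $A$ finite and nonempty, to one further point $x_0$. For finite-dimensional $G\subseteq Y^*$ and $0<\eps<1$, composing $f$ with a slightly shrunken operator from (F2) gives a homomorphism $g:A\to Y$ with $\|g(x)\|\le\|f(x)\|$ and
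\begin{equation}\label{approx}
|\chi(g(x)-f(x))|\le\eps\|\chi\|\qquad(x\in A,\ \chi\in G).
\end{equation}
Choose $y$ with $\|y-g(x)\|\le\|x_0-x\|+\eps$ for $x\in A$. As $G$ increases and $\eps\to0$, these points form a bounded net, and any weak* cluster point will serve as $f(x_0)$.

The second condition clearly implies the third, and the third implies the first by (F2).
\end{proof}

\begin{lem}\label{preserved}
Let $X\ar Y$ with $X$ a plane, and put $Z=Y^{**}$. Then $\ext B_Z\subseteq\ext B_{Z^{**}}$.
\end{lem}

\begin{proof}
Suppose $e\in\ext B_Z$ and $\|e\pm z\|\le1$ with $0\ne z\in Z^{**}$. Choose $x\in X$ with $\langle x,u_2\rangle_2=0$ and $0<\|x\|<\|z\|/2$, so that $\|u_2\pm x\|>1$. By (F2) there is $z'\in Z$ with $\|z'\|\ge\|z\|/2$ and $\|e\pm z'\|\le\|u_2\pm x\|$. Extend the homomorphism $\pm u_2\mapsto\pm e$, $x\mapsto z'$ by Lemma~\ref{bidual}. Its value at $0$ must be $0$, as $e$ is extreme. So $\|z'\|\le\|x\|$, a contradiction.
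\end{proof}

\section{Correspondences between Banach spaces}\label{seccorr}

In this section we add distant points to the domain of a homomorphism. The large balls about their images behave like half-spaces, and this lets us impose linear conditions on a one-point extension. The first lemma is a form of the criterion of Buck and Phelps for extreme functionals \cite{buck}.

\begin{lem}\label{flat}
Let $\varphi\in\ext B_{Y^*}$, $y_1,\dots,y_m\in Y$ and $\eps>0$. Then there is $a\in Y$, with $\varphi(a)$ as large as we wish, such that $\|a+y_i\|\le\varphi(a+y_i)+\eps$ for all $i$.
\end{lem}

\begin{proof}
The function $s(y)=\|y\|-\varphi(y)$ is sublinear and nonnegative. Let $U=\{y:s(y)<\eps/(m+1)\}$. If $U-U\ne Y$, then some nonzero $\chi\in Y^*$ is bounded on $U$. After scaling, $|\chi|\le s$, so $\|\varphi\pm\chi\|\le1$, which is impossible. Thus $y_i=p_i-q_i$ with $p_i,q_i\in U$. Take $a=b+\sum q_i$, where $b\in U$ and $\varphi(b)$ is large.
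\end{proof}

\begin{prop}\label{linear}
Let $X\ar Y$ with $X$ a plane. Let $u\in X$ be a smooth unit vector with support functional $\xi$, and let $\varphi\in\ext B_{Y^*}$. If $v\in X$ and $w\in Y^{**}$ satisfy $\|w\|\le\|v\|$ and $\varphi(w)=\xi(v)$, then there is a linear $T:X\to Y^{**}$ with
\[ \|T\|\le1,\qquad Tv=w,\qquad\varphi\circ T=\xi. \]
In particular, $Tu\in F_\varphi$.
\end{prop}

\begin{proof}
We first show that a homomorphism $f:A\to Y^{**}$ with $\varphi\circ f=\xi$ on $A$ extends to one on $X$ with the same property. As in Lemma~\ref{bidual}, we need only treat a finite nonempty $A$ and one new point $x_0$. Take $g$ as in \eqref{approx}, with $\varphi\in G$. Apply Lemma~\ref{flat} to $0$ and the points $\pm g(x)$. By \eqref{deriv} we may take $R=\varphi(a)$ so large that the points $x_\pm=\pm(R+2\eps)u$ satisfy
\[ \|x_\pm-x_0\|\le R+3\eps\mp\xi(x_0). \]
We have $\|2a\|\le\|x_+-x_-\|$, and for $x\in A$,
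\[ \|\pm a-g(x)\|\le R+2\eps\mp\xi(x)\le\|x_\pm-x\|. \]
So we may add $x_\pm\mapsto\pm a$ to $g$. Since $X\ar Y$, there is $y\in Y$ with $\|y-g(x)\|\le\|x_0-x\|+\eps$ for $x\in A$, and
\[ R\mp\varphi(y)\le\|\pm a-y\|\le R+4\eps\mp\xi(x_0). \]
Thus $|\varphi(y)-\xi(x_0)|\le4\eps$, and a weak* cluster point of these $y$ is the required value.

Apply this to $tv\mapsto tw$ $(t\in\R)$ to obtain $f:X\to Y^{**}$. We make $f$ linear by the standard averaging method \cite[Chapter 7]{bl}. Using invariant means over $t\in\R$ and over $x'\in X$, evaluated in the weak* sense, put
\[ f_1(x)=\operatorname{mean}_t\big(f(x+tv)-tw\big),\qquad Tx=\operatorname{mean}_{x'}\big(f_1(x'+x)-f_1(x')\big). \]
Both averaged functions are bounded by $\|x\|$. The map $f_1$ is a homomorphism with $\varphi\circ f_1=\xi$ and $f_1(x+v)=f_1(x)+w$. Hence $T$ is additive, $\|Tx\|\le\|x\|$, $Tv=w$ and $\varphi\circ T=\xi$.
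\end{proof}

Next we compare extreme functionals with extreme points.

\begin{lem}\label{zeta}
Let $X\ar Y$ with $X$ a plane, let $\varphi\in\ext B_{Y^*}$ and $e\in\ext B_{Y^{**}}$, and suppose that $c=\varphi(e)$ has $|c|<1$. Then there is $\zeta\in Y^{***}$ which vanishes on $F_\varphi$, has norm at most $1$ on $\ker\varphi\subseteq Y^{**}$, and satisfies $\zeta(e)>0$. If $X$ is Euclidean, we may take $\zeta(e)\ge\sqrt{1-c^2}$.
\end{lem}

\begin{proof}
Choose $v_1,v_2\in X$ of norm $1$ with $\langle u_1,v_1\rangle_1=0$ and $\langle u_2,v_2\rangle_2=c$. Put $\lambda=|v_1|_1$ and $h=|v_2-cu_2|_2>0$. In the Euclidean case $h/\lambda=\sqrt{1-c^2}$. We claim that $\|e-p\|\ge h/\lambda$ for each $p\in\lin F_\varphi$ with $\varphi(p)=c$.

Suppose instead that $w=e-p$ has norm $r<h/\lambda$. Proposition~\ref{linear}, with $u=u_1$ and $v=rv_1$, gives $a\in F_\varphi$ such that $\|Ra\pm w\|^2\le R^2+\lambda^2r^2$ for all $R$. Write $p=p_1-p_2$, where $p_1,p_2$ are nonnegative multiples of members of $F_\varphi$. Put $\beta=\varphi(p_1+p_2)$ and $y=Ra+p_1+p_2$. Then $\|y\|=R+\beta$, and as $R\to\infty$,
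\[ \|y\pm e\|\le\|Ra\pm w\|+\beta\pm c\le R+\beta\pm c+\frac{\lambda^2r^2}{2R}. \]
On the other hand, $x=(R+\beta-R^{-3/2})u_2$ satisfies
\[ \|x\pm v_2\|\ge|x\pm v_2|_2=R+\beta\pm c+\frac{h^2}{2R}+o(1/R). \]
So for large $R$ the map $\pm v_2\mapsto\pm e$, $x\mapsto y$ is a homomorphism. Any extension sends $0$ to $0$, since $e$ is extreme, and yet $\|y\|>\|x\|$. This proves the claim.

Fix $a_0\in F_\varphi$. By the claim and the Hahn--Banach theorem, there is a functional $\zeta$ of norm $1$ on $\ker\varphi$ which vanishes on $\ker\varphi\cap\lin F_\varphi$ and has $\zeta(e-ca_0)\ge h/\lambda$. Extend it by $\zeta(a_0)=0$.
\end{proof}

Finally, the order defined by any unit vector has an approximate Riesz interpolation property. The link between this property and intersections of balls comes from \cite{lin}.

\begin{lem}\label{riesz}
Let $X\ar Y$ with $\dim X\ge2$, let $e\in Y$ be a unit vector, and let $\eps>0$. If $(y_i)$ and $(z_j)$ are nonempty finite families in $Y$ with $y_i\le z_j$ for all $i,j$, then there is $y\in Y$ with
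\[ y_i-\eps e\le y\le z_j+\eps e\qquad\text{for all }i,j. \]
If $X$ is an infinite-dimensional Hilbert space and all $\|z_j\|\le N$, then $\|y\|$ can be bounded in terms of $N$ and $\eps$ alone.
\end{lem}

\begin{proof}
Unless $X$ is an infinite-dimensional Hilbert space, replace it by a plane. Let $u$ be a smooth unit vector with support functional $\xi$, and put $\delta=\eps/3$. Choose $v_j,v_i'\in\ker\xi$ so that $v_j\mapsto z_j$ and $v_i'\mapsto y_i$ are each homomorphisms. By \eqref{deriv}, choose $R>0$ with $\|Ru-v_j\|\le R+\delta$ for all $j$, and then $R'>0$ such that for all $i,j$,
\[ \|(R+R')e+y_i-z_j\|\le R+R'+\delta,\qquad\|(R'+\delta)u+v_i'\|\le R'+2\delta. \]
The map
\[ v_j-Ru\mapsto z_j-Re,\qquad v_i'+(R'+\delta)u\mapsto y_i+R'e \]
is a homomorphism, because $\xi$ differs by $R+R'+\delta$ between the two groups of points. Extending it to $0$ with error $\delta$ gives $y$ with
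\[ \|y-z_j+Re\|\le R+2\delta,\qquad\|y_i+R'e-y\|\le R'+3\delta. \]
Evaluating on $S_e$ gives the first assertion. For the second, take the $v_j$ orthogonal and of norm $2N$, and take $R=2N^2/\delta$. Then $\|y\|\le N+2R+2\delta$.
\end{proof}

\section{Non-Hilbert domains}\label{secnon}

Here we prove Theorem~\ref{pairs}(a). The main point is that the functional in Lemma~\ref{zeta} cannot exist unless $X$ is Euclidean.

\begin{lem}\label{sign}
Let $X\ar Y$, where $X$ is a plane which is not Euclidean. Then $|\varphi(e)|=1$ for all $\varphi\in\ext B_{Y^*}$ and $e\in\ext B_{Y^{**}}$.
\end{lem}

\begin{proof}
If not, take $\zeta$ from Lemma~\ref{zeta}. The map $Q=(\varphi,\zeta):Y^{**}\to\R^2$ is onto, so the closure $C$ of $Q(B_{Y^{**}})$ is a symmetric convex body containing $(1,0)$.

Let $u\in X$ be any smooth unit vector, with support functional $\xi$. Choose a nonzero $\omega\in X^*$ with $\omega(u)=0$, and define $L_t=(\xi,t\omega):X\to\R^2$. Let $s\ge0$ be the largest number with $L_s(B_X)\subseteq C$. We show that $L_s(B_X)=C$.

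Take $w\in B_{Y^{**}}$ with $|\varphi(w)|<1$ and $\zeta(w)>0$. There is a unit vector $v\in X$ with $\xi(v)=\varphi(w)$ and $\omega(v)>0$. Let $T$ be given by Proposition~\ref{linear}. Since $\zeta(Tu)=0$, we have $QT=L_t$ for some $t$. Here $t>0$ because $t\omega(v)=\zeta(w)$, and $t\le s$ because $\|T\|\le1$. Hence $Qw=L_tv$ lies on the segment from $L_s(\xi(v)u)$ to $L_sv$, and so in $L_s(B_X)$. The points $\pm Qw$ of this kind are dense in $C$, so $L_s(B_X)=C$.

Now $L_su=(1,0)$, and $C$ does not depend on $u$. So the group of linear isometries of $X$ is transitive on the smooth unit vectors. This group is therefore conjugate to an infinite closed subgroup of $O(2)$. Such a subgroup contains all rotations, so $X$ is Euclidean, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pairs}(a)]
Let $Y$ be an $L_1$-predual and $f:A\to Y$ a homomorphism with $A\subseteq X$ finite. Let $j$ be an isometric embedding of $f(A)$ in some $\ell_\infty^n$. As $\ell_\infty^n$ is hyperconvex, $j\circ f$ extends to $X$. By (F1), $j^{-1}$ can be extended one point at a time along a countable dense subset of $\ell_\infty^n$, and so to all of $\ell_\infty^n$. The composite of these two extensions extends $f$.

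Conversely, let $X\ar Y$. By (F7) we may take $X$ to be a non-Euclidean plane. Put $Z=Y^{**}$ and choose $e\in\ext B_Z$. By Lemmas~\ref{bidual} and \ref{preserved} we can apply Lemma~\ref{sign} to $Z$ and $e$, obtaining $\ext B_{Z^*}\subseteq S_e\cup-S_e$. So the norm of $Z$ is the supremum norm on $S_e$, and
\[ B(z,r)=\{y\in Z:z-re\le y\le z+re\}. \]
If finitely many balls $B(z_i,r_i)$ meet pairwise, then $z_i-r_ie\le z_j+r_je$ for all $i,j$. By Lemma~\ref{riesz}, the balls $B(z_i,r_i+\eps)$ have a common point for each $\eps>0$. Weak* compactness now shows that $Z$ is hyperconvex, and (F1) applies.
\end{proof}

\section{Hilbert domains}\label{sechil}

We now prove Theorem~\ref{pairs}(b). After checking that the stated targets work, we show that the extreme functionals of any target fall into Hilbert subspaces, and then assemble these subspaces into a module.

\subsection{The stated spaces are targets}

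\begin{lem}\label{suff}
If $Y^{**}$ is a Hilbert $C(K)$-module, then every Hilbert space $X$ is $\HH$-morphic to $Y$.
\end{lem}

\begin{proof}
Let $f:A\to Y^{**}$ be a homomorphism with $A$ finite, and let $x_0\in X$. For $k\in K$ put $|z|_k=\langle z,z\rangle(k)^{1/2}$. Kirszbraun's theorem, applied to $\lin f(A)$ modulo the kernel of this seminorm, gives $y^k\in Y^{**}$ with $|y^k-f(x)|_k\le\|x_0-x\|$ for $x\in A$. These inequalities hold to within $\eps$ on a neighbourhood of $k$. Combining finitely many $y^k$ by a partition of unity shows that $X\ar Y^{**}$. Thus $X\ar Y$ for every Hilbert space $X$.

To remove the error, let $f$ take values in $Y$, and work in $X\oplus_2\R$. Suppose that $y_n\in Y$ satisfies
\[ \|y_n-f(x)\|^2\le\|x_0-x\|^2+4^{-n}\qquad(x\in A). \]
Then we may add $(x_0,2^{-n})\mapsto y_n$ to $f$. Extending to $(x_0,0)$ with small error gives $y_{n+1}$, satisfying the next such inequality, with $\|y_{n+1}-y_n\|\le2^{1-n}$. The limit of the $y_n$ is an exact one-point extension. So $f$ extends along a countable dense subset of $\lin A$, hence to $\lin A$, and hence to $X$ by orthogonal projection.
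\end{proof}

\subsection{Blocks}

Throughout this subsection $X\ar Y$, where $X$ is the Euclidean plane with orthonormal basis $u,v$. By Lemma~\ref{bidual}, each result also applies with $Y^{**}$ in place of $Y$.

Call a pair $(a,n)$ in $Y^{**}$ \emph{round} if $\|\alpha a+\beta n\|^2\le\alpha^2+\beta^2$ for all $\alpha,\beta$. In this case $\chi(a)^2+\chi(n)^2\le1$ for all $\chi\in B_{Y^*}$. For $\varphi\in\ext B_{Y^*}$, Proposition~\ref{linear} gives the following.
\begin{enumerate}
\item[(R)] If $w\in B_{Y^{**}}$ and $c=\varphi(w)$, then $w=ca+\sqrt{1-c^2}\,n$ for some round pair $(a,n)$ with $a\in F_\varphi$ and $\varphi(n)=0$. In particular, $\|Ra-w\|^2\le R^2-2Rc+1$ for all $R$.
\end{enumerate}
The \emph{block} of $\varphi$ is the closed subspace
\[ H_\varphi=\{\chi\in Y^*:\chi\text{ is constant on }F_\varphi\}, \]
and we call these subspaces the blocks of $Y$. We will use this observation:
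\begin{enumerate}
\item[(M)] If $b,y\in Y^{**}$ and $\|b\pm y\|\le\varphi(b)$, then $y$ vanishes on $H_\varphi$.
\end{enumerate}
Indeed, the hypothesis forces both $b+y$ and $b-y$ to lie in $\varphi(b)F_\varphi$.

\begin{lem}\label{faces}
\begin{enumerate}
\item[(i)] $\ext B_{Y^*}\subseteq\ext B_{Y^{***}}$.
\item[(ii)] For distinct $\varphi_1,\dots,\varphi_m\in\ext B_{Y^*}$ there are $a_k\in F_{\varphi_k}$ and $c>0$ with $\|a_k+a_l\|\le2-c$ whenever $k\ne l$.
\item[(iii)] For $\varphi,\psi\in\ext B_{Y^*}$ there is $c\in[-1,1]$ with $\|\alpha\varphi+\beta\psi\|^2=\alpha^2+2c\alpha\beta+\beta^2$ for all $\alpha,\beta\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\varphi\in\ext B_{Y^*}$ be the midpoint of $\chi,\chi'\in B_{Y^{***}}$, so that $\chi=1$ on $F_\varphi$. With $w,a$ as in (R) we have $\chi(w)\ge R-\|Ra-w\|$. Letting $R\to\infty$ gives $\chi(w)\ge\varphi(w)$ for all $w$, so $\chi=\varphi$.

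(ii) For $k<l$ choose $w\in B_Y$ with $\varphi_k(w)>\varphi_l(w)$. Apply (R) to $\varphi_k,w$ and to $\varphi_l,-w$, obtaining $a_{kl}\in F_{\varphi_k}$ and $a_{lk}\in F_{\varphi_l}$. Then
\[ R\|a_{kl}+a_{lk}\|\le2R-\varphi_k(w)+\varphi_l(w)+O(1/R), \]
so $\|a_{kl}+a_{lk}\|<2$. Let $a_k$ be the average of the $a_{kl}$ over $l\ne k$.

(iii) Let $c$ be the maximum of $\psi$ on $F_\varphi$. For $w,a,n$ as in (R), the vector $p=(\psi(a),\psi(n))$ lies in the unit disc and has first coordinate at most $c$. So
\[ (\alpha\varphi+\beta\psi)(w)^2\le|\alpha(1,0)+\beta p|^2\le\alpha^2+2c\alpha\beta+\beta^2. \]
For the reverse inequality choose $w\in F_\varphi$ with $\psi(w)=c$, and apply (R) to $\psi,w$. On the resulting round pair, $\psi$ takes the values $(1,0)$. Since $\varphi(w)=1$, the values of $\varphi$ are $(c,\sqrt{1-c^2})$. This gives the required lower bound.
\end{proof}

The next lemma uses several long segments of $X$ which cross at the origin.

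\begin{lem}\label{cross}
Let $\varphi_1,\dots,\varphi_m\in\ext B_{Y^*}$ be distinct, and let $(e,n)$ be a round pair with $e\in F_{\varphi_k}$ for all $k$. Then there is $y\in Y^{**}$ with $\|y\|\le5$ which agrees with $n$ on $H_{\varphi_1}$ and vanishes on $H_{\varphi_2},\dots,H_{\varphi_m}$.
\end{lem}

\begin{proof}
Take $a_k$ and $c$ from Lemma~\ref{faces}(ii). Let $s_1=2$, and let $s_2,\dots,s_m\in[-1,0]$ be distinct. Let $n_1=n$, and $n_k=0$ for $k\ge2$. For large $R$ put $t=R^{-1/2}$ and
\[ x_k=\sqrt{R^2-s_k^2}\,u+s_kv,\qquad b_k=(R-t)e+ta_k, \]
so that $\|x_k\|=\|b_k\|=\varphi_k(b_k)=R$. We claim that
\[ \pm x_k\mapsto n_k\pm b_k,\qquad5v\mapsto0 \]
is a homomorphism. The distance between $x_k$ and $-x_k$ is preserved. For $k\ne l$ and $R$ large,
\begin{align*}
\|n_k-n_l\pm(b_k-b_l)\|&\le\|n_k-n_l\|+2t\le|s_k-s_l|\le\|x_k-x_l\|,\\
\|n_k-n_l+b_k+b_l\|&\le\sqrt{4(R-t)^2+1}+t(2-c)\\
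&=2R-ct+O(1/R)\le2\sqrt{R^2-4}\le\|x_k+x_l\|.
\end{align*}
Lastly, $\|n_k\pm b_k\|\le R+1/R$, while $\|5v\mp x_k\|^2\ge R^2+5$. This proves the claim.

Let $y$ be the value of an extension at $0$. Then $\|y\|\le5$ and $\|b_k\pm(n_k-y)\|\le R$ for each $k$, so (M) completes the proof.
\end{proof}

Let $H_\varphi^0$ consist of the functionals in $Y^*$ which vanish on $F_\varphi$, so that $H_\varphi=\R\varphi\oplus H_\varphi^0$. Its unit ball is
\begin{equation}\label{disc}
D_\varphi=\{\zeta\in Y^*:\varphi(y)^2+\zeta(y)^2\le\|y\|^2\text{ for all }y\in Y\}.
\end{equation}
Indeed, (R) shows that the unit ball lies in $D_\varphi$. Conversely, the inequality in \eqref{disc} extends to $Y^{**}$ by Goldstine's theorem, and then forces $\zeta$ to vanish on $F_\varphi$. In particular $D_\varphi$ is weak* compact, so $H_\varphi^0$ is weak* closed by the Krein--\v{S}mulian theorem.

\begin{prop}\label{blocks}
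Let $\varphi\in\ext B_{Y^*}$. Then $H_\varphi$ is a Hilbert space, in which $H_\varphi^0$ is the orthogonal complement of $\varphi$. It contains every Hilbert subspace of $Y^*$ containing $\varphi$. Each unit vector $\psi\in H_\varphi$ is extreme in $B_{Y^*}$, and $H_\psi=H_\varphi$.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{For each unit vector $\zeta\in H_\varphi^0$ and each $a\in F_\varphi$, there is a round pair $(a,n)$ with $\zeta(n)=1$.}

Choose $w\in F_\zeta$. Then $\varphi(w)=0$ by \eqref{disc}, so by (R) there is $a'\in F_\varphi$ with $(a',w)$ round. For $N>0$ put $R=N^2$, $h=\sqrt{1+2/N}$ and $b=Ra'+Na$. Consider the map
\[ tu\mapsto ta\quad(|t|\le N),\qquad hv\pm(R+N)u\mapsto w\pm b. \]
With $s=N\mp t\in[0,2N]$ we have
\[ \|w\pm b-ta\|^2\le\big(\sqrt{R^2+1}+s\big)^2\le(R+s)^2+h^2, \]
so this is a homomorphism. Let $n_N$ be the value of an extension at $hv$. Then $\|n_N-ta\|^2\le h^2+t^2$ for $|t|\le N$. Also $\|b\pm(w-n_N)\|\le\varphi(b)$, so $\zeta(n_N)=1$ by (M). Take $n$ to be a weak* cluster point as $N\to\infty$.

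Necessarily $\varphi(n)=0$. Together with \eqref{disc}, this shows that
\begin{equation}\label{pyth}
\|\alpha\varphi+\beta\zeta\|^2=\alpha^2+\beta^2.
\end{equation}

\textbf{Step 2.} \emph{Let $\psi=\alpha\varphi+\beta\zeta$ be a unit vector, with $\zeta$ as above. If $\psi$ is the midpoint of $\psi_1,\psi_2\in B_{Y^*}$, then $\psi_1,\psi_2\in\alpha\varphi+H_\varphi^0$.}

For $a\in F_\varphi$ take $n$ from Step 1. Then $\psi(\alpha a+\beta n)=1$, so $\psi_i(\alpha a+\beta n)=1$. As $(a,n)$ is round, this forces $\psi_i(a)=\alpha$.

\medskip
\textbf{Step 3.} \emph{$H_\varphi$ is a Hilbert space.}

Suppose $y\in Y$ has positive maximum on $D_\varphi$. The maximisers form a weak* compact face $G$ of $D_\varphi$, consisting of unit vectors. By Step 2, $\ext G\subseteq\ext B_{Y^*}$. Suppose that $G$ has distinct extreme points $\zeta_1,\zeta_2$. Their midpoint has norm $1$, so there is $e\in F_{\zeta_1}\cap F_{\zeta_2}$. By \eqref{disc}, $\varphi$ vanishes on both these faces, so $\varphi\in H_{\zeta_1}\cap H_{\zeta_2}$. By (R) there is $n\in F_\varphi$ with $(e,n)$ round. Lemma~\ref{cross} now gives an element on which $\varphi$ is both $1$ and $0$. Hence $G$ is a single point, which is extreme in $B_{Y^*}$.

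Being weak* closed, $H_\varphi^0$ is the dual of a quotient of $Y$. So by (F6), the members of $\ext B_{Y^*}$ are norm dense in the unit sphere of $H_\varphi^0$. Taking limits, the conclusion of Lemma~\ref{faces}(iii) holds for any two unit vectors of $H_\varphi^0$. On a plane in $H_\varphi^0$, the squared norm therefore agrees with a quadratic form near each nonzero point. By connectedness it is a single quadratic form. By (F7) and \eqref{pyth}, $H_\varphi$ is a Hilbert space and $H_\varphi^0$ is orthogonal to $\varphi$.

\medskip
It now follows from Step 2 that all unit vectors of $H_\varphi$ are extreme in $B_{Y^*}$. If $L\subseteq Y^*$ is a Hilbert subspace containing $\varphi$, then each $a\in F_\varphi$ restricts to $\langle\varphi,\cdot\rangle$ on $L$, so $L\subseteq H_\varphi$. Applying this twice gives $H_\psi=H_\varphi$.
\end{proof}

By this proposition and Lemma~\ref{faces}(i), each block of $Y$ is the intersection of $Y^*$ with a block of $Y^{**}$. So distinct blocks of $Y$ lie in distinct blocks of $Y^{**}$.

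\begin{lem}\label{index}
If $e\in Y$ is extreme in $B_{Y^{**}}$, then each block of $Y$ contains exactly one member of $S_e$.
\end{lem}

\begin{proof}
Uniqueness holds because blocks are strictly convex. For existence, let $\varphi\in\ext B_{Y^*}$ and $c=\varphi(e)$; we may assume $|c|<1$. Take $\zeta$ from Lemma~\ref{zeta}, with $\zeta(e)\ge\sqrt{1-c^2}$. By (R), $\zeta|_Y\in D_\varphi$. Then $c\varphi+\sqrt{1-c^2}\,\zeta|_Y$ lies in $H_\varphi\cap S_e$.
\end{proof}

By Lemma~\ref{preserved}, this applies to the space $Z=Y^{**}$ and any $e\in\ext B_Z$. We deduce that different blocks are uniformly far apart.

\begin{lem}\label{indep}
\begin{enumerate}
\item[(i)] If $H_1,\dots,H_m$ are distinct blocks, $\chi_k\in H_k$ and $\dim H_1\ge2$, then $\|\chi_1\|\le5\|\chi_1+\dots+\chi_m\|$.
\item[(ii)] If $\varphi,\psi\in\ext B_{Y^*}$ lie in different blocks, then $\|\varphi-\psi\|\ge1/5$.
\end{enumerate}
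\end{lem}

\begin{proof}
Put $Z=Y^{**}$.

(i) Assume $\|\chi_1\|=1$. Choose a unit vector $\varphi_1\in H_1$ orthogonal to $\chi_1$, and choose $e\in\ext F_{\varphi_1}\subseteq\ext B_Z$. For $k\ge2$, the block of $Z$ containing $H_k$ has a unit vector $\varphi_k$ with $\varphi_k(e)=1$. Step 1 above, applied to $Z$, gives a round pair $(e,n)$ in $Z^{**}$ with $\chi_1(n)=1$. Lemma~\ref{cross}, applied to $Z$, then gives $y\in Z^{**}$ with $\|y\|\le5$ and $(\chi_1+\dots+\chi_m)(y)=1$.

(ii) The functionals $\varphi,\psi$ lie in different blocks of $Z$. If one of these has dimension at least $2$, apply (i) to $Z$. Otherwise, by Lemma~\ref{index}, both functionals take only the values $\pm1$ on $\ext B_Z$. Since $\varphi-\psi$ attains its norm on $\ext B_Z$, this norm is $2$.
\end{proof}

\subsection{There are no other targets}

Let $X\ar Y$, where $X$ is a Hilbert space of dimension at least $2$. We treat the two hypotheses of Theorem~\ref{pairs}(b) separately.

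\bigskip\noindent\textbf{Case 1. $Y$ has no subspace isomorphic to $\ell_1$}

\begin{prop}\label{atomic}
In this case $Y^*$ is the $\ell_1$-sum of the blocks of $Y$. Hence $Y^{**}$ is an $\ell_\infty$-sum of Hilbert spaces.
\end{prop}

\begin{proof}
By (F3), summation maps the unit ball of the $\ell_1$-sum onto a dense subset of $B_{Y^*}$, so it is a metric quotient map. We must show that it is injective.

Suppose $\sum\chi_k=0$ and $\sum\|\chi_k\|<\infty$, where the $\chi_k$ are nonzero and lie in distinct blocks. They also lie in distinct blocks of $Z=Y^{**}$. Lemma~\ref{indep}(i), applied to $Z$ and to partial sums, shows that each of these blocks of $Z$ is one-dimensional. Fix $e\in\ext B_Z$. By Lemma~\ref{index}, $\chi_k=\lambda_k\varphi_k$ with $\varphi_k\in\ext B_{Z^*}$ and $\varphi_k(e)=1$.

Apply Lemma~\ref{faces}(ii) to $Z$ and $\varphi_1,\dots,\varphi_m$, obtaining $a_k\in Z^{**}$ and $c>0$. In the order on $Z^{**}$ defined by $e$, each of
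\[ 0,\qquad e-(e-a_1)/c \]
lies below each of
\[ e,\qquad(e-a_k)/c\quad(2\le k\le m). \]
Lemma~\ref{riesz} gives $y\in Z^{**}$ with $\varphi_1(y)\ge1-\eps$, with $|\varphi_k(y)|\le\eps$ for $2\le k\le m$, and with $|\varphi_k(y)|\le1+\eps$ for all $k$. Evaluating $\sum\chi_k$ at $y$ and letting $\eps\to0$ gives $|\lambda_1|\le\sum_{k>m}|\lambda_k|$. As $m$ is arbitrary, $\lambda_1=0$, a contradiction.
\end{proof}

\noindent\textbf{Case 2. $X$ is infinite-dimensional}

\medskip
Now the blocks need not span $Y^*$. We first strengthen the separation of points in Lemma~\ref{indep}(ii) to a separation of compact sets.

\begin{lem}\label{lift}
In this case there is a constant $M$ such that, for each unit vector $e\in Y$ and each $z\in Y$, some $z'\in Y$ agrees with $z$ on $S_e$ and has $\|z'\|\le M\max_{S_e}|z|$.
\end{lem}

\begin{proof}
We may take $X=\ell_2$. We may also take $Y$ separable. Indeed, form a countable rational subspace containing $e,z$ and closed under choices of approximate one-point extensions, for domains and new points in a countable dense subset of $X$ and for rational errors. Its closure $Y_0$ satisfies $X\ar Y_0$, since a finite homomorphism scaled by $1-\delta$ remains a homomorphism under small perturbations. By the Hahn--Banach theorem, the set $S_e$ for $Y$ restricts onto that for $Y_0$.

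Write $S=S_e$, which is now metrisable. We first prove:
\begin{enumerate}
\item[($*$)] Let $L\subseteq\ext S$ be nonempty and compact, and let $z_1,\dots,z_m$ have norm at most $N$ and exceed $t$ on $L$. Then there is $y$, with norm bounded in terms of $N$ alone, such that $y>t-1$ on $L$ and $y\le z_j+e$ for all $j$.
\end{enumerate}
For $\varphi\in L$ choose $t'$ with $t<t'<\min_j\varphi(z_j)$. Lemma~\ref{flat} gives $a$ with $\|a-z_j\|\le\varphi(a)-t'$ for all $j$. Then $y_\varphi=a-(\varphi(a)-t')e$ lies below every $z_j$, and $\varphi(y_\varphi)>t$. Finitely many of the sets $\{y_\varphi>t\}$ cover $L$, so ($*$) follows from Lemma~\ref{riesz} with $\eps=1$.

Let $L_1,L_2\subseteq\ext S$ be disjoint, nonempty and compact. Any $\varphi\in L_1$ and $\psi\in L_2$ lie in different blocks, since $\|\varphi+\psi\|=2$. By Lemma~\ref{indep}(ii), after adding a multiple of $e$, some element of norm at most $70$ is greater than $3$ at $\varphi$ and less than $-3$ at $\psi$. Fix $\varphi$, use compactness of $L_2$, and apply ($*$) with $L=\{\varphi\}$. This gives $w_\varphi$, of norm at most an absolute constant, with $\varphi(w_\varphi)>2$ and $w_\varphi<-2$ on $L_2$.

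Finitely many of the sets $\{w_\varphi>2\}$ cover $L_1$. Apply ($*$) to $L_2$ and the corresponding elements $-w_\varphi$. We obtain $y$ with
\[ y<-1\text{ on }L_1,\qquad y>1\text{ on }L_2,\qquad\|y\|\le M_0, \]
where $M_0\ge2$ is an absolute constant. If $L_1$ or $L_2$ is empty, one of $\pm2e$ has these properties.

Let $\rho:Y\to A(S)$ be restriction. Represent $\theta\in A(S)^*$ by a measure $\mu$ as in (F4). Choose $L_1,L_2$ inside the negative and positive sets of a Hahn decomposition, carrying all but $\eps$ of $|\mu|$. Then $\theta(\rho y)\ge\|\mu\|-\eps-M_0\eps$. Hence $\|\rho^*\theta\|\ge\|\theta\|/M_0$ for all $\theta$. It follows that every $g\in A(S)$ has a preimage of norm at most $2M_0\|g\|$.
\end{proof}

\begin{prop}\label{module}
In this case $Z=Y^{**}$ is a Hilbert $C(K)$-module.
\end{prop}

\begin{proof}
Fix $e\in\ext B_Z$, and let $K=\ext S_e\subseteq Z^*$. By Lemma~\ref{index}, the blocks of $Z$ are the spaces $H_k$ for $k\in K$. For $z\in Z$ let $z_k\in H_k$ be the vector representing $z$ on $H_k$. Since the blocks contain all extreme functionals,
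\[ \|z\|=\sup_{k\in K}|z_k|,\qquad|e_k|=1,\qquad k(z)=\langle z_k,e_k\rangle. \]

\textbf{Step 1.} \emph{$K$ is compact and extremally disconnected, and $Z|_K=C(K)$.}

By Lemma~\ref{lift} applied to $Z$, the order unit space $E=Z|_{S_e}$ is complete, and its bounded subsets lift to bounded subsets of $Z$. Its state space is $S_e$. The formulae above show that for $N\ge0$,
\begin{equation}\label{cone}
z\ge0\text{ and }\|z\|\le N\quad\Longleftrightarrow\quad\|Re-z\|^2\le R^2+N^2\text{ for all }R\ge0.
\end{equation}
So positivity is preserved by bounded weak* limits. Hence every decreasing net in $E$ which is bounded below has an infimum, namely the restriction of a weak* cluster point of bounded lifts of a tail.

For $g,g'\in E$, consider the elements of $E$ which strictly exceed both throughout $S_e$. By Lemma~\ref{riesz} they are directed downwards, and their infimum is the supremum of $g$ and $g'$. Thus $E$ is a Dedekind complete vector lattice, and (F5) applies.

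\medskip
\textbf{Step 2.} \emph{For clopen $U\subseteq K$ and $w\in Z$, there is an element $1_Uw\in Z$ whose components are $w_k$ on $U$ and $0$ elsewhere.}

Assume $U\ne\emptyset,K$. Choose $h\in Z$ which, as a function on $K$, is $0$ on $U$ and $1$ elsewhere. Put $N=\|h\|$ and $R=N^2\ge1$, and let $0<\eps<1$. By \eqref{cone}, for large $R'>R$ the map
\[ 0\mapsto0,\qquad Nv\mapsto-h,\qquad(R'+\eps)u\mapsto R'e-h \]
is a homomorphism, where $u,v\in X$ are orthonormal. Let $Ra$ be the value of an extension at $Ru$. Then
\[ \|a\|\le1,\qquad\|Ra+h\|\le R+\tfrac12,\qquad\|R'e-h-Ra\|\le R'+\eps-R. \]
So $k(a)\le1-1/(2R)$ off $U$, and $k(a)\ge1-\eps$ on $U$. Construct $b$ in the same way from $K\setminus U$. Then $k(a+b)\le2-c$ on $K$, where $c\in(0,1]$ does not depend on $\eps$.

Put $\eta=c/4$, $a'=(1-\eta)e+\eta a$ and $b'=(1-\eta)e+\eta b$. Then $\|a'-b'\|\le2\eta$, and computing in each block gives
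\[ \|a'+b'\|^2\le4-4c\eta(1-\eta)\le4-12\eta^2. \]
Take unit vectors $x,x'\in X$ with $\|x-x'\|=3\eta$, so that $\|x+x'\|^2=4-9\eta^2$. After scaling $w$ by a positive factor independent of $\eps$, the map
\[ \pm x\mapsto w\pm a',\qquad\pm x'\mapsto\pm b' \]
is a homomorphism. The value $y$ of an extension at $0$ satisfies $\|a'\pm(y-w)\|\le1$ and $\|b'\pm y\|\le1$. Now $|a'_k|\ge1-\eps$ on $U$, and $|b'_k|\ge1-\eps$ off $U$. So the parallelogram law gives $|y_k-w_k|^2\le2\eps$ on $U$, and $|y_k|^2\le2\eps$ off $U$. As $\eps\to0$, these elements $y$ converge in norm to the required element.

Locally constant functions are dense in $C(K)$, so $Z$ is a $C(K)$-module under $(gz)_k=g(k)z_k$.

\medskip
\textbf{Step 3.} \emph{For each $z\in Z$ the function $k\mapsto|z_k|$ is continuous.}

We have $|z_k|^2=k(z)^2+\max\{\zeta(z)^2:\zeta\in D_k\}$. By \eqref{disc}, the set of pairs $(k,\zeta)$ with $k\in K$ and $\zeta\in D_k$ is weak* compact. So the function is upper semicontinuous.

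Assume $\|z\|\le1$. For $r>0$ let $O=\{k:|z_k|<r\}$, an open set whose closure $U$ is clopen. For lower semicontinuity it suffices to show that $\|1_Uz\|\le r$. Let $V$ increase through the clopen subsets of $O$, and put
\[ e^V=e-1_{U\setminus V}e,\qquad z^V=1_{U\setminus V}z. \]
Then $\|e^V\pm z^V\|\le1$, so a weak* cluster point $(e',z')$ of these pairs has $\|e'\pm z'\|\le1$. By \eqref{cone}, $e'\ge e^V$ for every $V$. So $k(e')\ge1$ on the dense set $O\cup(K\setminus U)$, and hence on $K$. The parallelogram law in each block gives $z'=0$. Thus $1_Uz$ is a weak* cluster point of the elements $1_Vz$, each of which has norm at most $r$.

\medskip
By polarisation, $\langle z,z'\rangle(k)=\langle z_k,z'_k\rangle$ defines the required $C(K)$-valued form.
\end{proof}

Lemma~\ref{suff} and Propositions~\ref{atomic} and \ref{module} prove Theorem~\ref{pairs}(b). Corollary~\ref{refl} follows from Theorem~\ref{pairs}, Lemma~\ref{bidual} and Proposition~\ref{atomic}. Indeed, a reflexive space does not contain $\ell_1$, a reflexive $L_1$-predual is some $\ell_\infty^n$, and a reflexive $\ell_\infty$-sum has finitely many summands.

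\section{The class $\HH$ and the extension property}\label{secself}

Part (i) of Theorem~\ref{self} is immediate from Theorem~\ref{pairs}(a) and the theorem of Kirszbraun and Valentine. For part (ii) we must pass from finite families of balls to arbitrary ones, in a space which need not be a dual. The next lemma is a transfinite counterpart of the argument in \cite{loc} with a smallest set having no common neighbour. It uses the extremal functions of Isbell \cite{isb}.

\begin{lem}\label{star}
Let $\kappa$ be the least size of a pairwise intersecting family of closed balls in $X$ with no common point, and suppose that $\kappa$ is infinite. Then $B_X$ contains $\kappa$ points at mutual distance $2$.
\end{lem}

\begin{proof}
Let the balls be $B(y_\alpha,r_\alpha)$ for $\alpha<\kappa$. Call $f:X\to[0,\infty)$ \emph{admissible} if $f(x)+f(x')\ge\|x-x'\|$ for all $x,x'$. The function $\inf_\alpha(\|x-y_\alpha\|+r_\alpha)$ is admissible, and by Zorn's lemma there is a minimal admissible $f$ below it.

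The number $\delta=\inf f$ is positive. Otherwise a sequence with $f(x_n)\to0$ would be Cauchy, and its limit would lie in every $B(y_\alpha,r_\alpha)$. Since no single value of $f$ can be lowered,
\[ f(x)=\sup_{x'\in X}\big(\|x-x'\|-f(x')\big)\qquad(x\in X). \]

The balls $B_x=B(x,f(x))$ meet pairwise, so any fewer than $\kappa$ of them have a common point. We may therefore choose $z_\alpha,z'_\alpha$ recursively, for $\alpha<\kappa$, with
\[ z_\alpha\in\bigcap_{\beta<\alpha}\big(B_{z_\beta}\cap B_{z'_\beta}\big),\qquad\|z_\alpha-z'_\alpha\|\ge f(z_\alpha)+f(z'_\alpha)-\delta/4. \]
Put $p_\alpha=z_\alpha-z'_\alpha$. For $\alpha<\gamma$, both $z_\gamma$ and $z_{\gamma+1}$ lie in $B_{z_\alpha}\cap B_{z'_\alpha}$. So
\[ \|p_\alpha\pm(z_\gamma-z_{\gamma+1})\|\le f(z_\alpha)+f(z'_\alpha). \]
Also $\|z_{\gamma+1}-z'_\gamma\|\le f(z'_\gamma)$. As $f(z_\gamma)\ge\delta$, we obtain
\[ \|p_\alpha\pm p_\gamma\|\le f(z_\alpha)+f(z'_\alpha)+f(z'_\gamma)\le\|p_\alpha\|+\|p_\gamma\|-\delta/2. \]

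Let $c_\alpha=4p_\alpha/\delta$, which has norm at least $7$, and put $C_\alpha^\pm=B(\pm c_\alpha,\|c_\alpha\|-1)$. By the last inequality, any two of these balls with different subscripts meet. Each of them meets $B_X$, while $C_\alpha^+$ and $C_\alpha^-$ are at distance $2$. By minimality of $\kappa$ there are points
\[ x_\alpha\in B_X\cap C_\alpha^+\cap\bigcap_{\beta<\alpha}C_\beta^-\qquad(\alpha<\kappa). \]
For $\beta<\alpha$ we have $x_\beta\in C_\beta^+$ and $x_\alpha\in C_\beta^-$, so $\|x_\alpha-x_\beta\|=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{self}(ii)]
Hilbert spaces and hyperconvex spaces have the property, as recalled in Section~\ref{secintro}. Conversely, suppose $(X,X)$ has the extension property, but $X$ is neither. Let $B(y_\alpha,r_\alpha)$, $\alpha<\kappa$, be a smallest pairwise intersecting family with no common point. By part (i), $X$ is an $L_1$-predual, so $\kappa$ is infinite by (F1). Take points $x_\alpha$ from Lemma~\ref{star}.

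For $\alpha\ne\beta$, a functional norming $x_\alpha-x_\beta$ takes the values $1$ and $-1$ at these two points. Hence
\[ \|r_\alpha x_\alpha-r_\beta x_\beta\|=r_\alpha+r_\beta\ge\|y_\alpha-y_\beta\|. \]
So $r_\alpha x_\alpha\mapsto y_\alpha$ is a homomorphism. The value of an extension at $0$ lies in every ball of the family, a contradiction.
\end{proof}

\section{The remaining pairs}\label{secopen}

Theorem~\ref{pairs} does not decide which spaces $Y$ containing $\ell_1$ are targets for a Euclidean space of finite dimension at least $2$. Lemma~\ref{suff} gives a sufficient condition, and all our results on blocks hold for such targets. Infinite dimension was needed only for the norm bound in Lemma~\ref{riesz}, where we placed arbitrarily many well-separated points in one bounded set. The open question is therefore whether every space to which the Euclidean plane is $\HH$-morphic is also one to which $\ell_2$ is $\HH$-morphic.

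There is also a finer problem when $Y$ is not a dual space and $X\ne Y$, since the extension property can then be strictly stronger than being $\HH$-morphic. For example, every space is $\HH$-morphic to $c_0$, but Lancien and Randrianantoanina \cite{lr} showed that $(X,c_0)$ has the extension property only when $X$ is finite-dimensional. For non-Hilbert $X$, Theorem~\ref{pairs}(a) reduces this finer problem to the case where $Y$ is an $L_1$-predual.

\end{document}
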